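\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\triple}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\eps}{\boldsymbol\varepsilon}
\newcommand{\perm}{\boldsymbol\epsilon}
\newcommand{\bnu}{\boldsymbol\nu}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\gr}{gr}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\title{Identification of fully anisotropic \\ piezoelectric scatterers from \\ short-time electrical measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An inverse problem for a three-dimensional piezoelectric solid immersed in an acoustic fluid is studied. Voltages are applied on a piece of the surface and the induced charge is recorded on the same piece. However small the piece and however short the time interval, these data are shown to determine the mass density, the 21 elastic moduli, the 18 piezoelectric moduli and a scalar factor in the permittivity, as smooth functions of position, provided that they are known near the boundary. This holds for an open and dense set of materials and for almost every homogeneous one, each of them being distinguished from all other smooth materials of the class. No material symmetry, analyticity, smallness or convexity is assumed. The proof turns the Laplace domain data into an overdetermined differential system for the difference of two materials, which is analyzed through the geometry of the complex slowness surface.
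\end{abstract}

%
\section{Introduction}
%
Piezoelectric solids convert voltage into deformation and deformation into charge, which makes them the basic component of devices for active vibration control and ultrasonic testing. Their transient interaction with a surrounding fluid is well understood as a direct problem. S\'anchez-Vizuet and Sayas \cite{SaSa} analyzed a coupled boundary and finite element discretization in the Laplace domain, sharper estimates were obtained in \cite{BrSaSa}, and electrical control of the solid was studied in \cite{AnBrSa}. These works take the material tensors as given. In practice the tensors have to be inferred, and the quantities at hand are the electrical ones; see \cite{KaLaMoKa} for the fitting of constant tensors to impedance curves. Behind such methods, and behind any use of the solid as its own sensor, lies the question of how much of the interior can be seen from the electrodes.

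Even for purely elastic solids and complete mechanical boundary data, the corresponding question is open in general. Global uniqueness for smooth isotropic materials has been obtained only recently \cite{OAI,DiDoDuZh}. For anisotropic materials there are results at the boundary \cite{IlSaScWi}, while the interior results known to us need additional structure: piecewise constant tensors \cite{CaNaOk}, piecewise analytic tensors with symmetries \cite{HoNaZh}, or special transversely isotropic media \cite{MaRa}. Moreover, a dynamic experiment must last long enough for elastic waves to reach the region of interest and return. This last restriction is absent in fractional models \cite{KoLiWa}.

This article answers the question for generic smooth piezoelectric materials whose permittivity is a scalar multiple of a fixed matrix. We work with the model of \cite{SaSa} on an arbitrary Lipschitz domain, and prove that if a generic material and an arbitrary second one agree near the boundary and have the same electrical response on some patch during some time interval, then all their 41 coefficient functions agree everywhere (Theorem \ref{the:6.1}). Generic means belonging to an open and dense set. The same is true for almost every homogeneous crystal (Theorem \ref{the:6.2}), in which therefore no smooth interior defect can go unnoticed.

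No waiting time is needed because the electric potential obeys an elliptic equation, so that a boundary voltage loads the whole body at once. For large values of the Laplace parameter the displacement can be eliminated, leaving a scalar equation whose coefficients are \emph{differential} operators. We show that equality of the data forces the equations of the two materials to be intertwined by differential operators. This is a local, overdetermined system for the difference of the materials, and the main work is to prove that it has the unique continuation property.

Several ingredients come from elsewhere. The electrostatic arguments use the exponential solutions of Sylvester and Uhlmann \cite{SyUh} and the treatment of partial data in \cite{AmUh}, and Lemma \ref{lem:3.4} is akin to the higher order linearized Calder\'on problems of \cite{SahSal}. The idea that irreducibility lets one sheet of a slowness surface speak for all the others is due to de Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{HoIlLaVa}. The monodromy argument in Lemma \ref{lem:4.2} follows \cite{PiSc}, and Section 5 is in the spirit of Gromov's treatment of generic differential operators \cite[Section 2.3.8]{Gr}.

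The model and the measurements are described in Section 2. Section 3 passes to the Laplace domain and derives the overdetermined system. Its symbol is studied in Section 4, and Section 5 shows that for generic materials it is of finite type. The two uniqueness theorems are proved in Section 6, and their limitations are discussed in Section 7.

\paragraph{Background and notation.}
The $L^2$ brackets $(\cdot,\cdot)_O$ and $\langle\cdot,\cdot\rangle_\Gamma$, the dot product and the Frobenius product (a colon) are bilinear also for complex arguments. Brackets without a subscript are taken over the solid. We write $\zeta\odot a:=\frac12(\zeta a^\top+a\zeta^\top)$, and $\adj\mathbf H$ is the adjugate of a matrix. A differential operator is \emph{supported in} $K$ if its coefficients are smooth and vanish outside $K$. Projective spaces $\mathbb P^n$ are complex. We use without further comment Krull's intersection theorem, the fact that complete intersections have no embedded primes, and the theorems of Sard and Bertini.

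%
\section{Problem statement}
%
\paragraph{Geometric considerations.}
The solid is a bounded connected Lipschitz domain $\Omega_-\subset\mathbb R^3$ with boundary $\Gamma$ and outward normal $\bnu$. The fluid fills $\Omega_+:=\mathbb R^3\setminus\overline\Omega_-$ and has constant density $\rho_f$ and sound speed $c$. We have $\Gamma=\overline\Gamma_D\cup\overline\Gamma_N$ with $\Gamma_D,\Gamma_N$ disjoint and relatively open, and $H^1_D$ is the subspace of $H^1(\Omega_-)$ with vanishing trace on $\Gamma_D$. The electrodes cover $B\cap\Gamma$, where $B$ is any open ball such that $\varnothing\neq B\cap\Gamma\subset\Gamma_D$.

\paragraph{Physical parameters and tensors.}
A symmetric positive definite matrix $\perm_0$ is fixed throughout. A \emph{material} is a function
\[
m=(\rho,\mathbf C,\mathbf e,\kappa)\in\mathcal C^\infty(\overline\Omega_-;\mathbb R^{41}),
\]
where $\rho$ and $\kappa$ are positive, $\mathbf C$ is a symmetric positive definite operator on $\mathbb R^{3\times3}_{sym}$, and $\mathbf e:\mathbb R^3\to\mathbb R^{3\times3}_{sym}$ is linear. The set of materials is denoted $\mathcal M$. The stress and the electric displacement are
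\[
\boldsymbol\sigma:=\mathbf C\eps(\mathbf u)+\mathbf e\nabla\psi,\qquad
\mathbf D:=\mathbf e^\top\eps(\mathbf u)-\perm\nabla\psi,\qquad \perm:=\kappa\perm_0,
\]
where $\eps(\mathbf u)$ is the symmetric gradient.

\paragraph{The PDE model.}
Fix an integer $\ell\ge0$, and let $\mu\in\mathcal C^\infty_c(B)$ be a voltage profile. The acoustic potential $v$, the displacement $\mathbf u$ and the electric potential $\psi$ are causal distributions in time such that
\begin{subequations}\label{eq:2.1}
\begin{alignat}{2}
\Delta v&=c^{-2}v_{tt} &\qquad&\text{in }\Omega_+,\\
\nabla\cdot\boldsymbol\sigma=\rho\mathbf u_{tt},\quad \nabla\cdot\mathbf D&=0 &&\text{in }\Omega_-,\\
\mathbf u_t\cdot\bnu+\partial_\nu v=0,\quad \boldsymbol\sigma\bnu+\rho_fv_t\bnu&=\mathbf 0 &&\text{on }\Gamma,\\
\mathbf D\cdot\bnu&=0 &&\text{on }\Gamma_N,\\
\psi&=t_+^\ell\,\mu &&\text{on }\Gamma_D.
\end{alignat}
\end{subequations}
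This is the system of \cite{SaSa} without an incident wave. As in that reference, its solution is defined through the Laplace transform.

\paragraph{The measurements.}
We record the charge on the electrodes,
\[
Q_m(\mu,\mu'):=\langle\mathbf D\cdot\bnu,\mu'\rangle_\Gamma=(\mathbf D,\nabla\mu'),\qquad \mu,\mu'\in\mathcal C^\infty_c(B).
\]
Let $t_*>0$, and let $K\subset\Omega_-$ be a compact set such that $\Omega_-\setminus K$ is connected. When $\Gamma$ is connected, $K$ can be all of $\Omega_-$ but an arbitrarily thin boundary layer. We consider pairs $m_1,m_2\in\mathcal M$ such that
\begin{equation}\label{eq:2.2}
\begin{gathered}
m_1=m_2\quad\text{in }\Omega_-\setminus K,\\
Q_{m_1}(\mu,\mu')=Q_{m_2}(\mu,\mu')\quad\text{in }(-\infty,t_*)\qquad\forall\mu,\mu'\in\mathcal C^\infty_c(B).
\end{gathered}
\end{equation}
The material $m_1$ is called \emph{identifiable} if \eqref{eq:2.2} implies $m_2=m_1$, for every choice of $B$, $t_*$, $K$ and $m_2\in\mathcal M$. Not all materials are identifiable: if $\mathbf e\equiv0$, the data do not depend on $\rho$ or $\mathbf C$.

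Shrinking $B$, we may assume that $B\cap K=\varnothing$. Note also that $\mathbb R^3\setminus K$ is connected, since each of its components meets $\Omega_-\setminus K$.

%
\section{A Laplace domain problem for the potential}
%
\paragraph{A variational formulation.}
For triples $\Phi=(v,\mathbf u,\psi)$ and $\Phi'$ in $H^1(\Omega_+)\times H^1(\Omega_-)^3\times H^1(\Omega_-)$ we define the symmetric bilinear form
\begin{align*}
\mathcal A(\Phi,\Phi';s):=\;&s^2(\rho\mathbf u,\mathbf u')+(\boldsymbol\sigma,\eps(\mathbf u'))+(\mathbf D,\nabla\psi')\\
&-\rho_f(\nabla v,\nabla v')_{\Omega_+}-\rho_f(s/c)^2(v,v')_{\Omega_+}\\
&+\rho_fs\langle v,\mathbf u'\cdot\bnu\rangle_\Gamma+\rho_fs\langle v',\mathbf u\cdot\bnu\rangle_\Gamma
\end{align*}
and the energy
\begin{align*}
\triple{\Phi}_{|s|}^2:=\;&|s|^2(\rho\mathbf u,\overline{\mathbf u})+(\mathbf C\eps(\mathbf u),\eps(\overline{\mathbf u}))+(\perm\nabla\psi,\nabla\overline\psi)\\
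&+\rho_f\|\nabla v\|^2_{\Omega_+}+\rho_f\|sv/c\|^2_{\Omega_+}.
\end{align*}
Up to the factor $\ell!\,s^{-\ell-1}$, the Laplace transform of \eqref{eq:2.1} is
\begin{equation}\label{eq:3.1}
\psi-\mu\in H^1_D,\qquad \mathcal A(\Phi,\Phi';s)=0\quad\text{whenever }\psi'\in H^1_D.
\end{equation}
In terms of the operators
\[
\mathrm A\mathbf u:=-\nabla\cdot\mathbf C\eps(\mathbf u),\qquad
\mathrm B\psi:=-\nabla\cdot(\mathbf e\nabla\psi),\qquad
\mathrm L\psi:=-\nabla\cdot(\perm\nabla\psi),
\]
and of the formal transpose $\mathrm B^\top$, the interior equations are
\begin{equation}\label{eq:3.2}
(s^2\rho+\mathrm A)\mathbf u+\mathrm B\psi=\mathbf 0,\qquad \mathrm L\psi-\mathrm B^\top\mathbf u=0.
\end{equation}
We denote by $h_\mu$ the electrostatic potential, defined by $h_\mu-\mu\in H^1_D$ and $(\perm\nabla h_\mu,\nabla\varphi)=0$ for all $\varphi\in H^1_D$.

\begin{proposition}[Well-posedness and electrostatic limit]\label{prop:3.1}
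For $\mathrm{Re}\,s>0$, problem \eqref{eq:3.1} has a unique solution, and $\triple{\Phi}_{|s|}\le C(|s|/\mathrm{Re}\,s)\|\nabla\mu\|_{\Omega_-}$. For real $s\ge1$ the pair $(\mathbf u,\psi)$ is bounded in $\mathcal C^\infty(\Omega_-)$, and $\psi\to h_\mu$ in $\mathcal C^\infty(\Omega_-)$ as $s\to+\infty$.
\end{proposition}
\begin{proof}
With the test triple $\Phi^\sharp:=(-\overline{sv},\overline{s\mathbf u},-s\overline\psi)$ the piezoelectric and the interface terms are purely imaginary, so that
\[
\mathrm{Re}\,\mathcal A(\Phi,\Phi^\sharp;s)=(\mathrm{Re}\,s)\triple{\Phi}^2_{|s|}.
\]
The first claim follows from the inequalities of Korn and Poincar\'e and the Lax--Milgram lemma, applied to $\Phi-(0,\mathbf 0,\mu)$.

The system \eqref{eq:3.2} is strongly elliptic, so its solutions are smooth in $\Omega_-$. For real $s\ge1$ let $N_n(O):=s\|\mathbf u\|_{H^n(O)}+\|(\mathbf u,\psi)\|_{H^{n+1}(O)}$. We know that $N_0(\Omega_-)$ is bounded. Let $O\Subset O'\Subset\Omega_-$, and take $\chi\in\mathcal C^\infty_c(O')$ equal to one on $O$. We apply $\partial^\alpha$ with $|\alpha|=n$ to \eqref{eq:3.2}, test with $\chi^2\partial^\alpha\mathbf u$ and $\chi^2\partial^\alpha\psi$, and add. The leading piezoelectric terms cancel, and every commutator contains a factor bounded by $CN_{n-1}(O')$. The inequalities of Korn and Young give $N_n(O)\le CN_{n-1}(O')$ with $C$ independent of $s$, which proves the interior bounds.

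Finally $\|\mathbf u\|_{\Omega_-}\le C/s$, so $\mathbf u\rightharpoonup\mathbf 0$ in $H^1$. The electric equation then gives $\psi\rightharpoonup h_\mu$ in $H^1$, and the interior bounds upgrade the convergence.
\end{proof}

\paragraph{Elimination of the displacement.}
Put $\tau:=s^{-2}$ and introduce the formal series of differential operators
\begin{equation}\label{eq:3.3}
\mathrm U:=\sum_{j\ge1}(-\tau)^j(\rho^{-1}\mathrm A)^{j-1}\rho^{-1}\mathrm B,\qquad
\mathrm P:=\mathrm L-\mathrm B^\top\mathrm U.
\end{equation}
Thus $(s^2\rho+\mathrm A)\mathrm U=-\mathrm B$. The series $\mathrm P$ is formally symmetric, and its coefficient of $\tau^j$ has order at most $2j+2$. An expression containing such series is said to be $O(\tau^\infty)$ if, for each $N$, it is $O(\tau^N)$ as $s\to+\infty$ once the series are truncated far enough. Iterating $\mathbf u=-\tau\rho^{-1}(\mathrm A\mathbf u+\mathrm B\psi)$ and using Proposition \ref{prop:3.1}, we get
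\begin{equation}\label{eq:3.4}
\mathbf u-\mathrm U\psi=O(\tau^\infty),\qquad \mathrm P\psi=O(\tau^\infty)\qquad\text{in }\mathcal C^\infty(\Omega_-).
\end{equation}
The subscripts $1$ and $2$ on $\mathcal A,\mathrm A,\mathrm B,\mathrm L,\mathrm U,\mathrm P$ will refer to the two materials.

\begin{proposition}[An integral identity]\label{prop:3.2}
Assume \eqref{eq:2.2}. If $\Phi_1$ solves \eqref{eq:3.1} for $(m_1,\mu)$ and $\Phi_2$ solves it for $(m_2,\mu')$, then
\[
(\psi_2,(\mathrm P_2-\mathrm P_1)\psi_1)=O(\tau^\infty).
\]
\end{proposition}
\begin{proof}
By \eqref{eq:3.1} and the symmetry of $\mathcal A_2$, the Laplace transform of $Q_{m_1}(\mu,\mu')-Q_{m_2}(\mu,\mu')$ is $\ell!\,s^{-\ell-1}d(s)$, where $d(s):=(\mathcal A_1-\mathcal A_2)(\Phi_1,\Phi_2;s)$. This transform is bounded for $\mathrm{Re}\,s\ge1$ by Proposition \ref{prop:3.1}. The second causal primitive of the difference is therefore a continuous function of size $O(e^t)$, and it vanishes for $t<t_*$. Hence $d(s)$ decays exponentially as $s\to+\infty$. Integrating by parts,
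\begin{align*}
d(s)=\;&\big(\mathbf u_2,(s^2\rho_1+\mathrm A_1-s^2\rho_2-\mathrm A_2)\mathbf u_1+(\mathrm B_1-\mathrm B_2)\psi_1\big)\\
&+\big(\psi_2,(\mathrm B_1-\mathrm B_2)^\top\mathbf u_1-(\mathrm L_1-\mathrm L_2)\psi_1\big).
\end{align*}
By \eqref{eq:3.4} we can replace $\mathbf u_1$ with $\mathrm U_1\psi_1$, at the cost of $O(\tau^\infty)$. As $\mathrm U_1-\mathrm U_2$ is supported in $K$, the first line becomes
\[
-\big(\mathbf u_2,(s^2\rho_2+\mathrm A_2)(\mathrm U_1-\mathrm U_2)\psi_1\big)=\big(\psi_2,\mathrm B_2^\top(\mathrm U_1-\mathrm U_2)\psi_1\big).
\]
Adding the second line we obtain $(\psi_2,(\mathrm P_2-\mathrm P_1)\psi_1)$.
\end{proof}

\paragraph{Two electrostatic lemmas.}
We extend $\kappa$ to a smooth positive function on $\mathbb R^3$ that is constant near infinity. For two materials the extensions are chosen to agree outside $K$.

\begin{lemma}\label{lem:3.3}
Let $f$ be smooth and supported in $K$. If $(f,h_\mu)=0$ for all $\mu\in\mathcal C^\infty_c(B)$, then $(f,h)=0$ for every solution of $\mathrm Lh=0$ in a neighborhood of $K$.
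\end{lemma}
\begin{proof}
Let $w\in H^1_D$ satisfy $(\perm\nabla w,\nabla\varphi)=(f,\varphi)$ for all $\varphi\in H^1_D$. Taking $\varphi=\mu-h_\mu$ we get $(\perm\nabla w,\nabla\mu)=0$ for all $\mu$. The extension of $w$ by zero thus solves $\mathrm Lw=0$ in $B$. By unique continuation $w=0$ in $B$, and then in the connected set $\Omega_-\setminus K$. Hence $f=\mathrm Lw$ with $w$ smooth and supported in $K$, and we integrate by parts.
\end{proof}

\begin{lemma}\label{lem:3.4}
Let $\mathrm R$ be a differential operator of order at most $n$ supported in $K$, and assume that $(h',\mathrm Rh)=0$ whenever $\mathrm Lh=\mathrm Lh'=0$ near $K$. Then
\[
\mathrm R=\mathrm T\mathrm L-\mathrm L\mathrm S,
\]
where $\mathrm S,\mathrm T$ are differential operators of order at most $n-1$ supported in $K$, and $\mathrm S$ has order at most one in $\partial_3$.
\end{lemma}
\begin{proof}
The last property can be arranged at the end. Division gives $\mathrm S=\mathrm W\mathrm L+\mathrm S'$ with $\mathrm S'$ of order at most one in $\partial_3$, and we replace $(\mathrm S,\mathrm T)$ with $(\mathrm S',\mathrm T-\mathrm L\mathrm W)$. For the rest, a linear change of variables and the substitution $h\mapsto\kappa^{1/2}h$ reduce matters to $\mathrm L=-\Delta+V$ with $V\in\mathcal C^\infty_c(\mathbb R^3)$. We argue by induction on $n$, operators of negative order being zero.

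Let $r(x,\zeta)$ be the symbol of order $n$ of $\mathrm R$. Take $\zeta,k\in\mathbb C^3$ with $\zeta\neq0$ and $\zeta\cdot\zeta=\zeta\cdot k=0$. By \cite{SyUh}, on a ball containing $K$ there are solutions
\[
h=e^{i\lambda\zeta\cdot x}\big(1+O(\lambda^{-1})\big),\qquad
h'=e^{-i\lambda\zeta\cdot x}\big(e^{-ik\cdot x}+O(\lambda^{-1})\big),
\]
with remainders measured in $\mathcal C^n$. Letting $\lambda\to\infty$ in $\lambda^{-n}(h',\mathrm Rh)=0$, we find that the Fourier transform $\widehat r(k,\zeta)$ vanishes. Consequently $\widehat r(k,\zeta)/(k\cdot\zeta)$ is entire in $k$. By Malgrange's theorem \cite[Theorem 7.3.2]{Ho} there is a unique $\sigma(\cdot,\zeta)\in\mathcal C^\infty_c(\mathbb R^3)$ with
\begin{equation}\label{eq:3.5}
\zeta\cdot\nabla_x\sigma(x,\zeta)=r(x,\zeta).
\end{equation}

We claim that $\sigma$ is polynomial in $\zeta$. Under the quadratic parametrization of the cone $\zeta\cdot\zeta=0$, the restrictions of forms of degree $j$ are exactly the binary forms of degree $2j$. For real $k\neq0$, the binary quadratic $k\cdot\zeta$ has two distinct roots, so it divides $\widehat r(k,\cdot)$. If $n=0$ this gives $r=0$. Otherwise $\widehat\sigma(k,\cdot)$ is the restriction of a form of degree $n-1$. Lagrange interpolation at $2n-1$ fixed, pairwise non-parallel vectors $\zeta^j$ of the cone yields
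\[
\sigma(x,\zeta)=\sum_j\sigma(x,\zeta^j)\,l_j(\zeta),
\]
where the $l_j$ are fixed forms of degree $n-1$.

Outside $K$, \eqref{eq:3.5} is a homogeneous system with constant coefficients for the functions $\sigma(\cdot,\zeta^j)$, and its symbol is injective for real $k\neq0$. These functions are therefore analytic in the connected set $\mathbb R^3\setminus K$, and so vanish there. Finally, $r-\zeta\cdot\nabla_x\sigma=(\zeta\cdot\zeta)\,\theta(x,\zeta)$ for a form $\theta$ of degree $n-2$. With $D=-i\nabla$, the operator
\[
\mathrm R-\tfrac i2[\mathrm L,\sigma(x,D)]-\theta(x,D)\mathrm L
\]
has order at most $n-1$ and satisfies the hypotheses. This completes the induction.
\end{proof}

\begin{proposition}[Intertwining relation]\label{prop:3.5}
Assume \eqref{eq:2.2}. Then $\kappa_1=\kappa_2$, and there are formal series $\mathrm S=\sum_{j\ge1}\tau^j\mathrm S_j$ and $\mathrm T=\sum_{j\ge1}\tau^j\mathrm T_j$ such that
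\begin{equation}\label{eq:3.6}
\mathrm P_2(\mathrm I+\mathrm S)=(\mathrm I+\mathrm T)\mathrm P_1.
\end{equation}
The differential operators $\mathrm S_j,\mathrm T_j$ are supported in $K$ and have order at most $3j$, and $\mathrm S_j$ has order at most one in $\partial_3$.
\end{proposition}
\begin{proof}
Let $s\to\infty$ in Proposition \ref{prop:3.2} and apply Lemma \ref{lem:3.3} to each argument in turn. This shows that $(h',(\mathrm L_2-\mathrm L_1)h)=0$ whenever $\mathrm L_1h=\mathrm L_2h'=0$ near $K$. The Dirichlet-to-Neumann maps of $\mathrm L_1$ and $\mathrm L_2$ on a large ball thus coincide. After a linear change of variables these are smooth isotropic conductivity operators, which are determined by that map \cite{SyUh}. Hence $\kappa_1=\kappa_2$.

Suppose that the terms of $\mathrm S$ and $\mathrm T$ of index less than $j$ have been found, so that, with the remaining ones set to zero,
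\[
(\mathrm P_2-\mathrm P_1)+\mathrm P_2\mathrm S-\mathrm T\mathrm P_1=\tau^j\mathrm R+O(\tau^{j+1}).
\]
The operator $\mathrm R$ is supported in $K$, and its order is at most $\max_{i\ge1}(2i+2+3(j-i))=3j+1$. Apply this identity to $\psi_1$ and test with $\psi_2$. The three terms on the left are $O(\tau^\infty)$, by Proposition \ref{prop:3.2}, \eqref{eq:3.4} and the symmetry of $\mathrm P_2$. Dividing by $\tau^j$ and letting $s\to\infty$, we get $(h_{\mu'},\mathrm Rh_\mu)=0$. Lemmas \ref{lem:3.3} and \ref{lem:3.4} now give $\mathrm R=\mathrm T_j\mathrm L-\mathrm L\mathrm S_j$, which cancels the term of order $\tau^j$.
\end{proof}

\paragraph{An overdetermined system.}
Let $\delta:=m_2-m_1$, whose last component vanishes, and let $\dot{\mathrm P}[\delta]$ be the derivative of $\mathrm P$ at $m_1$ in the direction $\delta$. For an integer $J$ to be chosen in Section 4, we collect in a vector $Z$ the first 40 components of $\delta$ and the coefficients of $\mathrm S_j,\mathrm T_j$ for $j\le J$. Relation \eqref{eq:3.6} can be written as
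\[
\dot{\mathrm P}[\delta]+\mathrm P_1\mathrm S-\mathrm T\mathrm P_1=-(\mathrm P_2-\mathrm P_1-\dot{\mathrm P}[\delta])-(\mathrm P_2-\mathrm P_1)\mathrm S.
\]
Equating the coefficients of $\tau^j\partial^\alpha$ for $j\le J$, we obtain a finite system
\begin{equation}\label{eq:3.7}
\mathcal LZ=N\quad\text{in }\Omega_-,\qquad \operatorname{supp}Z\subset K.
\end{equation}
Here $\mathcal L$ is a linear differential operator whose coefficients are universal polynomials in $\rho_1^{-1}$, $m_1$ and the derivatives of $m_1$. The right-hand side is \emph{quadratic}. By this we mean that each of its components is a finite sum of products of a smooth function and two derivatives, of order zero or higher, of components of $Z$. Differential operators map quadratic expressions to quadratic expressions.

Give weight $0$ to $\delta$ and weight $2i-|\beta|$ to the coefficients of $\partial^\beta$ in $\mathrm S_i$ and $\mathrm T_i$, and let each derivative add one to the weight. The coefficient of $\tau^j$ in \eqref{eq:3.3} for $\mathrm P$ is built from multiplications and exactly $2j+2$ differentiations. By Leibniz' rule, the terms in row $(j,\alpha)$ of $\mathcal LZ$ have weight at most $2j+2-|\alpha|$, with equality exactly when no derivative falls on $m_1$. The principal symbol of $\mathcal L$ for these weights is thus obtained by freezing $m_1$.

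%
\section{Analysis of the symbol}
%
\paragraph{Plane waves.}
In this section $m$ is constant and complex. It ranges over
\[
\mathbb M:=\{(\rho,\mathbf C,\mathbf e,\kappa)\in\mathbb C^{41}:\rho\kappa\neq0\}.
\]
We define a $4\times4$ matrix $\mathbf H_m(\zeta',\zeta,s)$, linear in $m$, by
\begin{align*}
(a',\varphi')\cdot\mathbf H_m(\zeta',\zeta,s)(a,\varphi):=\;&s^2\rho\,a\cdot a'+\mathbf C(\zeta\odot a):(\zeta'\odot a')-\varphi\varphi'\perm\zeta\cdot\zeta'\\
&+\varphi\,\mathbf e\zeta:(\zeta'\odot a')+\varphi'\mathbf e\zeta':(\zeta\odot a).
\end{align*}
For $\zeta'=\zeta$ it is the symmetric matrix
\[
\mathbf H(\zeta,s)=\begin{pmatrix}s^2\rho\,\mathbf I+A(\zeta)&b(\zeta)\\ b(\zeta)^\top&-q(\zeta)\end{pmatrix},
\]
where $A$, $b(\zeta)=(\mathbf e\zeta)\zeta$ and $q(\zeta)=\perm\zeta\cdot\zeta$ are the symbols of $\mathrm A$, $\mathrm B$ and $\mathrm L$. The form $q$ is irreducible.

A tensor that is symmetric in two indices and skew in an overlapping pair vanishes. Together with a count of dimensions, this shows that $\mathbf e\mapsto b$ is a bijection onto the triples of quadratic forms, and that $\mathbf C\mapsto a\cdot A(\zeta)a$ is a bijection onto the biquadratic forms that are symmetric under $a\leftrightarrow\zeta$.

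The \emph{slowness surface} $\mathcal S_m\subset\mathbb P^3$ is defined by the form of degree eight
\begin{equation}\label{eq:4.1}
F(\zeta,s):=\det\mathbf H(\zeta,s)=-\rho^3s^6q(\zeta)+O(|\zeta|^4).
\end{equation}
Its singular points are the zeros of $\nabla F$. The origin $\zeta=0$ is an ordinary double point, and hence an isolated singularity. We identify $k\in\mathbb P^2$ with the point $(k,0)$ of the plane at infinity $s=0$.

\paragraph{The characteristic set.}
The symbols of $\mathrm U$ and $\mathrm P$ are
\[
a(\zeta,\tau):=-\tau(\rho\mathbf I+\tau A(\zeta))^{-1}b(\zeta),\qquad p(\zeta,\tau):=q(\zeta)-b(\zeta)\cdot a(\zeta,\tau),
\]
and $F=-\det(s^2\rho\mathbf I+A)\,p$. Differentiating \eqref{eq:3.3} we find
\[
-\dot{\mathrm P}=\mathrm U^\top(s^2\dot\rho+\dot{\mathrm A})\mathrm U+\mathrm U^\top\dot{\mathrm B}+\dot{\mathrm B}^\top\mathrm U.
\]
Take $Z$ to be a constant vector times $e^{ik\cdot x}$, and apply the operators to $e^{i\zeta\cdot x}$. With $\zeta':=\zeta+k$, the kernel of the symbol of $\mathcal L$ consists of the solutions $(\delta,S,T)$ of
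\begin{equation}\label{eq:4.2}
\beta(\zeta,\tau)=p(\zeta',\tau)S(\zeta,\tau)-T(\zeta,\tau)p(\zeta,\tau)\pmod{\tau^{J+1}},
\end{equation}
where
\[
\beta(\zeta,\tau):=(a(\zeta',\tau),1)\cdot\mathbf H_\delta(\zeta',\zeta,s)(a(\zeta,\tau),1)
\]
and $S,T$ are polynomials subject to the restrictions of Proposition \ref{prop:3.5}.

Let $\mathcal B_J\subset\mathbb M\times\mathbb P^2$ be the set of $(m,k)$ for which there is a nonzero solution. It is the zero set of the maximal minors of the symbol, which are homogeneous in $k$. A nonzero solution has $\delta\neq0$. Indeed, if $\delta=0$, the first nonzero pair $(S_j,T_j)$ satisfies $q(\zeta+k)S_j=T_jq(\zeta)$. Then $q$ divides $S_j$, and the restriction on the degree in $\zeta_3$ forces $S_j=T_j=0$.

It follows that the algebraic sets $\mathcal B_J$ decrease, so they are eventually equal to a set $\mathcal B$. \emph{We fix $J$ in \eqref{eq:3.7} so that $\mathcal B_J=\mathcal B$.} For $(m,k)\in\mathcal B$, the spaces of vectors $\delta$ for which \eqref{eq:4.2} is solvable are nonzero and decrease with $J$. Hence one $\delta\neq0$ serves for all $J$.

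For a point $o\in\mathbb P^3$, and with $y=(\zeta,s)$, we will use the ideal
\[
I_o:=\Big(F(y),\ \frac{F(y+to)-F(y)}{t}\Big)\subset\mathbb C[y,t].
\]
It describes the pairs of points of $\mathcal S_m$ that are aligned with $o$.

\begin{proposition}[Injectivity of the symbol]\label{prop:4.1}
The following three conditions together imply that $(m,k)\notin\mathcal B$.
\begin{itemize}
\item[\rm(a)] $\mathcal S_m$ has finitely many singular points and $I_k$ is a prime ideal of height two.
\item[\rm(b)] For a skew matrix $\mathbf W$ and a vector $w$, the form $\mathbf Wa\cdot A(\zeta)a+(w\cdot a)(b(\zeta)\cdot a)$ is symmetric under $a\leftrightarrow\zeta$ only if $\mathbf W=0$ and $w=0$.
\item[\rm(c)] With $X:=\mathbf ek$ and $Y:=\mathbf e\zeta$, the polynomial
\[
\Theta(\zeta):=Yk\cdot(Yk+X\zeta+Xk)-Xk\cdot Y\zeta
\]
is nonzero at some point of the curve $q(\zeta)=q(\zeta+k)=0$.
\end{itemize}
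\end{proposition}
\begin{proof}
Let \eqref{eq:4.2} be solvable for all $J$ with the same $\delta$. We have to show that $\delta=0$. A dot denotes differentiation in the direction $\delta$.

\emph{Step 1: the slowness surface does not move.} Take $\zeta_0$ with $q(\zeta_0)=q(\zeta_0+k)=0$. By Krull's theorem, $\beta$ belongs to the ideal generated by $p(\zeta,\tau)$ and $p(\zeta+k,\tau)$ in the local ring of $\mathbb C^4$ at $(\zeta_0,0)$. The zero set of this ideal has dimension at least two, and meets $\tau=0$ in a curve. Thus $\beta$ vanishes on a two-dimensional piece of it where $\tau\neq0$. There $\mathbf H(\zeta,s)$ has rank three and its kernel is spanned by $(a(\zeta,\tau),1)$, and likewise at $\zeta+k$. Consequently the homogeneous polynomial matrix
\[
\adj\mathbf H(\zeta+tk,s)\;\mathbf H_\delta(\zeta+tk,\zeta,s)\;\adj\mathbf H(\zeta,s)
\]
vanishes on a three-dimensional piece of the cone in $\mathbb C^5$ defined by $I_k$. By (a), its entries belong to $I_k$.

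Setting $t=0$, the entries of $\adj\mathbf H\,\dot{\mathbf H}\adj\mathbf H$ belong to $I':=(F,k\cdot\nabla_\zeta F)$. Differentiation of $\adj\mathbf H\,\mathbf H=F\,\mathbf I$ shows that this matrix equals $\dot F\adj\mathbf H$ modulo $F$. The form $F$ is irreducible by (a), and $k\cdot\nabla_\zeta F\neq0$ by \eqref{eq:4.1}, so all associated primes of $I'$ have height two. The zeros of $\adj\mathbf H$ are singular points of $\mathcal S_m$, so its entries generate an ideal of height at least three. Therefore $\dot F\in I'$, that is,
\[
\dot F=c_0F+l\;k\cdot\nabla_\zeta F
\]
for a constant $c_0$ and a linear form $l(\zeta,s)$. Compare the terms of degree at most two in $\zeta$, recalling that $\dot q=0$. We see that $l\,(k\cdot\nabla q)$ is a constant multiple of the irreducible form $q$. Hence $l=0$ and $\dot F=c_0F$.

\emph{Step 2: the perturbation is a change of units.} We use J\'ozefiak's resolution \cite{Jo}. It implies that if $\mathbf H$ is a symmetric polynomial matrix whose submaximal minors generate an ideal of height three (the largest possible value for a proper ideal of this kind), then every symmetric polynomial matrix $\mathbf N$ with $\operatorname{tr}(\mathbf N\adj\mathbf H)=0$ has the form $\mathbf G^\top\mathbf H+\mathbf H\mathbf G$. We apply this to $\mathbf N=\dot{\mathbf H}-\frac{c_0}4\mathbf H$ and keep the terms of degree two. The result is
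\[
\dot{\mathbf H}=\mathbf G^\top\mathbf H+\mathbf H\mathbf G,\qquad
\mathbf G=\begin{pmatrix}\mathbf G_0&z\\ w^\top&g\end{pmatrix}\ \text{constant}.
\]
The terms in $s^2$ give $z=0$ and $\mathbf G_0=c_1\mathbf I+\mathbf W$ with $\mathbf W$ skew. The last diagonal entry gives $g=0$. The upper left block then reads
\[
\tfrac12\,a\cdot\dot A(\zeta)a=c_1\,a\cdot A(\zeta)a+\mathbf Wa\cdot A(\zeta)a+(w\cdot a)(b(\zeta)\cdot a)\qquad\forall a,\zeta.
\]
By (b), $\mathbf W=0$ and $w=0$. Thus $\delta=c_1(2\rho,2\mathbf C,\mathbf e,0)$.

\emph{Step 3: conclusion.} Since $a(\zeta,\tau)=-\tau b(\zeta)/\rho+O(\tau^2)$, the coefficient of $\tau$ in $\beta$ is
\[
\frac{c_1}{\rho}\Big(2b(\zeta)\cdot b(\zeta')-(\mathbf e\zeta)\zeta'\cdot b(\zeta')-(\mathbf e\zeta')\zeta\cdot b(\zeta)\Big)=-\frac{c_1}\rho\,\Theta(\zeta).
\]
By \eqref{eq:4.2} it vanishes where $q(\zeta)=q(\zeta')=0$, so (c) gives $c_1=0$.
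\end{proof}

\paragraph{Geometry of the slowness surface.}
A line in the plane of a smooth curve of degree eight is called \emph{special} if it meets the curve in at most six distinct points. These are the multiple tangents and the inflectional tangents, and there are finitely many of them.

\begin{lemma}\label{lem:4.2}
Assume that $F$ defines a smooth curve $\mathcal C$ in a plane $\Pi\subset\mathbb P^3$. Then $\mathcal S_m$ has finitely many singular points, and $I_o$ is prime of height two for all but finitely many $o\in\Pi$. This includes every $o$ that lies neither on $\mathcal C$ nor on a special line.
\end{lemma}
\begin{proof}
The singular set misses $\Pi$, so it is finite, and $F$ is irreducible. We first note that $\mathcal S_m$ contains finitely many lines. By adjunction, a line avoiding the singular points has self-intersection $-6$, so it is an isolated point of the variety of lines of $\mathcal S_m$. If there were infinitely many lines, infinitely many would thus pass through one singular point, and $\mathcal S_m$ would be a cone. But a cone of degree eight has no isolated double point.

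Let $o\in\Pi$ lie on no line of $\mathcal S_m$ and on at most one special line. This excludes finitely many points, and none of those in the last sentence of the statement. Projection from $o$ makes $\mathcal C$ a connected branched covering of $\mathbb P^1$, of degree $n=8$ or, if $o\in\mathcal C$, of degree $n=7$. With at most one exception, the local monodromies are transpositions. Since their product is the identity, the monodromy group is generated by transpositions. Being transitive, it is the full symmetric group.

Choose coordinates $y=(y',y_4)$ with $o=(0,1)$. The polynomial $F(y',\cdot)$ has $n$ simple roots for $y'$ in a Zariski open set $V\subset\mathbb C^3$, and $V$ meets the image of $\Pi$. Over $V$, the zero set of $I_o$ is the covering formed by the ordered pairs $(y_4,y_4+t)$ of distinct roots. It is connected by the previous paragraph, and the two generators of $I_o$ have independent differentials on it. The fiber over any $y'\neq0$ is finite, because $F(y',\cdot)\not\equiv0$, and the fiber over $0$ has dimension at most two. The part of the zero set lying over $\mathbb C^3\setminus V$ thus has dimension at most two and contains no component. Hence $I_o$ is an irreducible and generically reduced complete intersection, and is therefore prime.
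\end{proof}

\begin{lemma}\label{lem:4.3}
Let $k\in\mathbb P^2$. The set of $m$ for which the curve $F(\zeta,0)=0$ is smooth, and $k$ lies neither on it nor on a special line, is Zariski open in $\mathbb M$. It contains points with any prescribed values of $\rho$ and $\kappa$.
\end{lemma}
\begin{proof}
For a smooth curve not containing $k$, the last condition says that the discriminant of the projection from $k$ has simple roots. This proves openness.

For the moment let $\perm$ be any complex symmetric matrix. Then $(\mathbf C,\mathbf e,-\perm)$ is an arbitrary symmetric bilinear form on $\mathbb C^{3\times3}_{sym}\times\mathbb C^3$. For $\zeta\neq0$ the map $(a,\varphi)\mapsto(\zeta\odot a,\varphi\zeta)$ is injective, so $(\mathbf C,\mathbf e,\perm)\mapsto\mathbf H(\zeta,0)$ is onto the symmetric matrices. By Sard's theorem, for almost every form the map $\zeta\mapsto\mathbf H(\zeta,0)$ is transversal on $\mathbb C^3\setminus\{0\}$ to the manifolds of matrices of each rank. The preimages for corank two or more are conic and have codimension at least three, so they are empty. Transversality in corank one means that $F(\cdot,0)$ has nonzero gradient. The curve is thus smooth for some form with $\perm$ invertible.

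Pulling the form back by $(X,d)\mapsto(gXg^\top,gd)$, with $g\in GL_3(\mathbb C)$, replaces $F(\zeta,0)$ with $(\det g)^2F(g\zeta,0)$ and $q$ with $q\circ g$. In this way we can arrange that $\perm=\kappa\perm_0$, and we remain free to use any $g$ preserving $q$. The orbit of $k$ under such $g$ is the conic $q=0$ or its complement. Neither is contained in the union of a smooth curve of degree eight and finitely many lines.
\end{proof}

\begin{lemma}\label{lem:4.4}
The set where {\rm(b)} or {\rm(c)} fails has codimension at least two in $\mathbb M\times\mathbb P^2$, and codimension at least one in each $\mathbb M\times\{k\}$.
\end{lemma}
\begin{proof}
Let $\mathcal Q$ be the six-dimensional space of quadratic forms. For fixed $(\mathbf W,w)$, the skew part of the form in (b) is a linear function of $(\mathbf C,\mathbf e)$ with values in $\Lambda^2\mathcal Q$.

If $w\neq0$, varying $\mathbf e$ gives all of $\mathcal Q_w\wedge\mathcal Q$, where $\mathcal Q_w$ is the space of multiples of $w\cdot a$. The rank is then at least $12$. Since $(\mathbf W,w)$ ranges in $\mathbb P^5$, this case contributes a set of codimension at least seven.

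If $w=0$ and $\mathbf W\neq0$, the operator $\mathcal W:=\mathbf Wa\cdot\nabla_a$ on $\mathcal Q$ is nonzero and annihilates $a\cdot a$. It is thus not a scalar, and there is $f$ with $f,\mathcal Wf$ independent. The choice $a\cdot A(\zeta)a=f(a)f'(\zeta)+f'(a)f(\zeta)$ gives a nonzero multiple of $\mathcal Wf\wedge f'+\mathcal Wf'\wedge f$. As $f'$ varies, these elements span a space of dimension four modulo $f\wedge\mathcal Q$. Since $\mathbf W$ ranges in $\mathbb P^2$, this case contributes a set of codimension at least two.

We turn to (c). If $q(k)\neq0$, the curve in (c) contains points $\zeta^1,\zeta^2$ such that $k,\zeta^1,\zeta^2$ are linearly independent. Then $X$ and $Y_i:=\mathbf e\zeta^i$ are independent coordinates for $\mathbf e$. For each $X$, $\Theta(\zeta^i)$ is a polynomial in $Y_i$ with nonzero leading part $Y_ik\cdot Y_ik$, so both values vanish only in codimension two. If $k$ lies on the conic $q=0$, then $\zeta=k$ belongs to the curve and $\Theta(k)=2Xk\cdot Xk$, which vanishes only in codimension one.
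\end{proof}

\begin{proposition}[Size of the characteristic set]\label{prop:4.5}
The set $\mathcal B$ has codimension at least two in $\mathbb M\times\mathbb P^2$, and it contains no set of the form $\mathbb M\times\{k\}$.
\end{proposition}
\begin{proof}
The second claim follows from Proposition \ref{prop:4.1} and the three lemmas. Suppose now that $\mathcal B$ contains an irreducible hypersurface. By Lemma \ref{lem:4.4}, condition (a) fails on a dense open subset of it. If the hypersurface projected onto $\mathbb M$, then (a) would fail for general $m$ and infinitely many $k$, against Lemmas \ref{lem:4.2} and \ref{lem:4.3}. It is therefore of the form $\mathcal H\times\mathbb P^2$, with $\mathcal H\subset\mathbb M$ an irreducible hypersurface.

For general $m\in\mathcal H$, (a) fails for general $k$. If $\mathcal S_m$ had finitely many singular points, a general plane $\Pi$ would cut it in a smooth curve, and Lemma \ref{lem:4.2} would give (a) for general $k$ on the line at infinity of $\Pi$. Hence $\mathcal S_m$ is singular along a curve. This curve avoids the origin and meets every plane $\Pi_n:=\{n\cdot\zeta=0\}$.

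Let $\mathcal H_n$ be the Zariski closure of the set of $m$ for which the section by $\Pi_n$ has a singular point other than the origin. We have shown that $\mathcal H\subset\mathcal H_n$. Fix $m_0$ with finitely many singular points. By Bertini's theorem, for general $n$ its section by $\Pi_n$ is smooth except for an ordinary node at the origin, and this persists for $m$ near $m_0$. Thus $\mathcal H_n\neq\mathbb M$, and $\mathcal H$ is a component of $\mathcal H_n$.

For any symmetric matrix $X$, the section by $\Pi_n$ does not change when we add $nn^\top\otimes X+X\otimes nn^\top$ to $\mathbf C$, or the map $\zeta\mapsto(n\cdot\zeta)X$ to $\mathbf e$. This connected group of translations preserves $\mathcal H_n$, and hence its component $\mathcal H$. As $n$ varies, these translations generate all translations in $(\mathbf C,\mathbf e)$. By Lemma \ref{lem:4.3}, a general point of $\mathcal H$ then has a smooth curve at infinity, which is a contradiction.
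\end{proof}

%
\section{Reduction to a system of finite type}
%
Proposition \ref{prop:4.5} leaves room for finitely many complex characteristic directions at every point of the solid. We now show that, when the material varies generically in space, they disappear after differentiating the system.

Let $\mathcal J$ be the ring of complex polynomials in $\rho^{-1}$, $\kappa^{-1}$ and independent variables $m^i_\alpha$ standing for the derivatives $\partial^\alpha m^i$ of the components of a material. It has unique factorization and carries the derivations $\partial_jm^i_\alpha:=m^i_{\alpha+e_j}$. The coefficients of $\mathcal L$ belong to $\mathcal J$, and any identity between operators with coefficients in $\mathcal J$ can be evaluated at any smooth material.

We use Gabber's theorem \cite{Ga} in the following form. \emph{Let $\mathcal D$ be a filtered ring such that $\gr\mathcal D$ is a commutative Noetherian $\mathbb Q$-algebra, and let $\mathcal N$ be a finitely generated $\mathcal D$-module with a good filtration. Then the radical of the annihilator of $\gr\mathcal N$ is closed under the Poisson bracket.} The same is then true of each of its minimal primes $\mathfrak p$. Indeed, if $f,g\in\mathfrak p$ and $h\notin\mathfrak p$ belongs to all the other minimal primes, then $\{hf,hg\}\equiv h^2\{f,g\}$ modulo $\mathfrak p$.

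\begin{proposition}[Finite type]\label{prop:5.1}
There are finitely many elements of $\mathcal J$, with no common prime factor, each of which has the following property. Calling it $a$, there is $n\ge1$ such that, for all $Z$,
\begin{equation}\label{eq:5.1}
a\,\partial^\alpha Z=\sum_{|\beta|<n}\mathbf a_{\alpha\beta}\,\partial^\beta Z+\mathcal K_\alpha\mathcal LZ,\qquad|\alpha|=n,
\end{equation}
where the matrices $\mathbf a_{\alpha\beta}$ and the differential operators $\mathcal K_\alpha$ have coefficients in $\mathcal J$.
\end{proposition}
\begin{proof}
It suffices to find, for each prime element $d\in\mathcal J$, such an $a$ not divisible by $d$. We then take any one of them, and a further one for each of its prime factors.

The localization $\mathcal O:=\mathcal J_{(d)}$ is a discrete valuation ring, so it is Noetherian, and the derivations extend to it. Let $\mathcal D$ be the ring of differential operators in $\partial_1,\partial_2,\partial_3$ over $\mathcal O$. Then $\gr\mathcal D=\mathcal O[k_1,k_2,k_3]$, with bracket
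\[
\{f,g\}=\sum_j\big(\partial_{k_j}f\,\partial_jg-\partial_jf\,\partial_{k_j}g\big).
\]
Let $\mathcal N$ be the $\mathcal D$-module generated by the components of $Z$ with relations $\mathcal LZ=0$, filtered by the weights of Section 3. The module $\gr\mathcal N$ is a quotient of the one presented by the symbol of $\mathcal L$, so it is annihilated by the maximal minors of that symbol. Let $\mathfrak p$ be a minimal prime over its annihilator. It is homogeneous in $k$ and closed under brackets. We claim that $k_1,k_2,k_3\in\mathfrak p$.

\emph{The case $\mathfrak p\cap\mathcal O=(d)$ does not occur.} In this case $\mathfrak p$ is stable under $\{\cdot,d\}=\sum_j(\partial_jd)\partial_{k_j}$. Applying this derivation to a minor $g(m,k)$ as many times as its degree in $k$, we see that $d$ divides $g(m,\nabla d)$, where $\nabla d:=(\partial_jd)_j$.

Let $r$ be the highest order of the derivatives that appear in $d$. At a general point of the hypersurface $d=0$, one of the forms
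\[
\sigma_i(\xi):=\sum_{|\alpha|=r}\frac{\partial d}{\partial m^i_\alpha}\,\xi^\alpha
\]
is nonzero, because $d$ is irreducible. There $\nabla d$ is an affine function of the variables of order $r+1$, and it is onto $\mathbb C^3$, since the transpose $\eta\mapsto((\eta\cdot\xi)\sigma_i(\xi))_i$ of its linear part is injective. Hence $g(m,k)=0$ for all $k$ and all minors $g$. The values of $m$ so obtained fill a set of codimension at most one in $\mathbb M$, which contradicts Proposition \ref{prop:4.5}.

\emph{The case $\mathfrak p\cap\mathcal O=0$.} Suppose for instance that $k_3\notin\mathfrak p$. The elements of $\mathfrak p$ that depend only on $(m,k)$ define an irreducible subvariety of $\mathcal B$ which projects onto $\mathbb M$. By Proposition \ref{prop:4.5} its general fiber is finite. On it, $\theta_1:=k_1/k_3$ and $\theta_2:=k_2/k_3$ are therefore algebraic functions of $m$.

Their homogenized minimal polynomials $g_j(m,k_j,k_3)$ belong to $\mathfrak p$. Modulo $\mathfrak p$, the differential of $g_j$ is a nonzero multiple of that of $k_j-\theta_j(m)k_3$. Thus $\{g_1,g_2\}\in\mathfrak p$ means that
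\[
\sum_i\frac{\partial\theta_2}{\partial m^i}\big(m^i_{e_1}-\theta_1m^i_{e_3}\big)=\sum_i\frac{\partial\theta_1}{\partial m^i}\big(m^i_{e_2}-\theta_2m^i_{e_3}\big)
\]
in the residue field of $\mathfrak p$. This field contains $\mathcal J$, so in it the variables $m^i_{e_j}$ are algebraically independent over the algebraic functions of $m$. All derivatives of $\theta_1$ and $\theta_2$ must then vanish. The subvariety is thus of the form $\mathbb M\times\{k\}$, which again contradicts Proposition \ref{prop:4.5}. The claim is proved.

It follows that $\gr\mathcal N$ vanishes in large degrees. For large $n$, the module $\mathcal N$ is then spanned over $\mathcal O$ by the derivatives of $Z$ of order less than $n$. Expressing those of order $n$ in this way and clearing denominators gives \eqref{eq:5.1} with $a\notin(d)$.
\end{proof}

%
\section{Uniqueness in the time domain}
%
\begin{theorem}[Generic materials]\label{the:6.1}
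There is a set $\mathcal G\subset\mathcal M$, open and dense for the $\mathcal C^\infty(\overline\Omega_-)$ topology, all of whose elements are identifiable. That is, if $m_1\in\mathcal G$ and $m_2\in\mathcal M$ satisfy \eqref{eq:2.2} for some $B$, $t_*$ and $K$, then
\[
\rho_1=\rho_2,\qquad\mathbf C_1=\mathbf C_2,\qquad\mathbf e_1=\mathbf e_2,\qquad\kappa_1=\kappa_2\qquad\text{in }\Omega_-.
\]
\end{theorem}
\begin{proof}
The elements given by Proposition \ref{prop:5.1} are functions on the space of jets of some order $r$. Having no common factor, their real common zeros are contained in a real algebraic set of codimension at least two. Fix a finite Whitney stratification of this set, and let $\mathcal G$ consist of the materials whose $r$-jet is transversal to it at all points of $\overline\Omega_-$. Transversality to a closed Whitney stratified set on a compact set is an open condition \cite{Tr}. By Sard's theorem it is achieved by adding to any given material almost any small polynomial of degree at most $r$. Thus $\mathcal G$ is open and dense.

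Let $m_1\in\mathcal G$, and let $\Omega'$ be the open set of points of $\Omega_-$ where at least one of the elements $a$, evaluated at $m_1$, is nonzero. Its complement is contained in finitely many submanifolds of dimension at most one, so $\Omega'$ is dense and connected. Assume \eqref{eq:2.2}, and let $Z$ be as in \eqref{eq:3.7}. The set of points of $\Omega'$ where $Z$ vanishes to infinite order is relatively closed, and it contains $\Omega'\setminus K\neq\varnothing$. We show that it is open.

Let $x_0$ be such a point, and let $\|\cdot\|_R$ be the maximum norm on the ball of radius $R$ about $x_0$. By \eqref{eq:3.7} and \eqref{eq:5.1}, there are $n$ and $M$ such that, for small $R$,
\[
\|\nabla^nZ\|_R\le C\sum_{j<n}\|\nabla^jZ\|_R+C\sum_{j\le M}\|\nabla^jZ\|_R^2.
\]
By Taylor's formula the first sum is at most $CR\|\nabla^nZ\|_R$, so it can be absorbed. The interpolation inequality between $\mathcal C^0$ and $\mathcal C^{4M}$, scaled from the unit ball, gives $\|\nabla^jZ\|_R\le CR^{-M}\|Z\|_R^{3/4}$ for $j\le M$, with $C$ depending on $Z$ but not on $R$. Therefore
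\[
\|Z\|_R\le CR^{-2M}\|Z\|_R^{3/2}.
\]
Since $\|Z\|_R$ decays faster than any power of $R$, it vanishes for small $R$. We conclude that $Z=0$ in $\Omega'$, and by density $m_1=m_2$.
\end{proof}

Homogeneous materials need not belong to $\mathcal G$. For them Section 5 is not needed, since $\mathcal L$ has constant coefficients.

\begin{theorem}[Homogeneous crystals]\label{the:6.2}
Every constant material outside a real algebraic subset of $\mathbb R^{41}$ of codimension at least two is identifiable. It is sufficient that conditions {\rm(a)--(c)} of Proposition \ref{prop:4.1} hold for one $k$.
\end{theorem}
\begin{proof}
By Propositions \ref{prop:4.5} and \ref{prop:4.1}, in both cases some maximal minor $g(k)$ of the symbol is a nonzero polynomial. Assume \eqref{eq:2.2} and extend $Z$ by zero. Cramer's rule and \eqref{eq:3.7} show that $g(D)Z=N'$ is quadratic.

H\"ormander's inequality \cite{Ho55} states that $\|g^{(\alpha)}(D)f\|_{L^2}\le C\|g(D)f\|_{L^2}$ for smooth $f$ supported in $K$, where $C$ depends only on $K$ and the degree of $g$. We choose $\alpha$ so that $g^{(\alpha)}$ is a nonzero constant, and apply the inequality to complex translates of $g$. This gives
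\begin{equation}\label{eq:6.1}
\int e^{\lambda x_1}|Z|^2\le C\int e^{\lambda x_1}|N'|^2\qquad\forall\lambda>0.
\end{equation}
Let $\phi(\xi):=\int_{x_1>\xi}|Z|^2$. Sobolev embedding and interpolation on half-spaces give $\int_{x_1>\xi}|N'|^2\le C\phi(\xi)^{3/2}$, with $C$ independent of $\xi$. By Fubini's theorem, \eqref{eq:6.1} implies
\[
\int_{\mathbb R}e^{\lambda\xi}\big(\phi(\xi)-C\phi(\xi)^{3/2}\big)\,d\xi\le0\qquad\forall\lambda>0.
\]
Suppose that $Z\neq0$, and let $\xi_0:=\max\operatorname{supp}\phi$. The function in parentheses is bounded, vanishes for $\xi\ge\xi_0$, and is positive on an interval ending at $\xi_0$. The integral is thus positive for large $\lambda$, which is a contradiction.
\end{proof}

%
\section{Conclusions}
%
For generic smooth piezoelectric scatterers, and for almost all homogeneous ones, the electrical response of an arbitrarily small patch over an arbitrarily short time determines the density and the complete elastic and piezoelectric tensors in the interior. No mechanical or acoustic measurement is used. The fluid enters only through the bound of Proposition \ref{prop:3.1}, and unique continuation for the elastic system is never invoked.

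The argument needs the material to be known near the boundary, and it needs the permittivity to be a scalar multiple of a fixed matrix so that exponential solutions are available. The set $\mathcal G$ is not explicit, and we have not checked conditions (a)--(c) for particular crystal classes. No stability estimate is claimed, and the absence of a minimal time is a property of the quasi-static model, in which the speed of light is infinite.

\end{document}
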